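\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\def\R{{\mathbb R}}
\def\vol{{\rm Vol}}
\def\area{{\rm Area}}
\def\mass{{\mathbf M}}
\def\C{{\mathcal C}}
\def\Sx{{\mathcal S}}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\FV}{FV}

\newtheorem{lema}{Lemma}
\newtheorem{theo}[lema]{Theorem}
\newtheorem{prop}[lema]{Proposition}
\newtheorem{cor}[lema]{Corollary}
\theoremstyle{definition}
\newtheorem{rmq}[lema]{Remark}

\title[Volume growth and isoperimetry in Hilbert geometries]%
{Simplices, volume growth and isoperimetry in Hilbert geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C60 (primary), 53C23, 53A15, 53A20 (secondary).}

\begin{document}

\begin{abstract}
We prove that every Hilbert geometry satisfies a linear isoperimetric
inequality away from the points at which it resembles a simplex.
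We deduce a characterisation of the amenable Hilbert geometries and of those
with zero volume entropy, and we determine the filling functions of every
Hilbert geometry in every dimension.
\end{abstract}

\maketitle

\section*{Introduction and statement of results}

A Hilbert geometry is the interior of a convex body, endowed with the
projectively invariant distance that the cross-ratio provides.

As far as volume growth is concerned there are two extreme examples. The
ellipsoid, which is the hyperbolic space, has the largest entropy
\cite{tholozan,vw}. The simplex, which is isometric to a normed space, has the
smallest asymptotic volume. Indeed Vernicos \cite{ver13} proved that in
dimension $n$ a ball of radius $r$ has volume at least $c_nr^n$, and that this
order of growth occurs only for polytopes. He conjectured that the simplex is
extremal, and this was proved by Vernicos and Walsh \cite{vw}.

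Our purpose is to show that the simplex is the only source of slow growth of
any kind, for balls, for arbitrary sets and for fillings of cycles. The model
is the following result, due to Benoist \cite{benoist03} and to Colbois and
Vernicos \cite{cv06}.

\begin{theo}\label{plane}
For a plane Hilbert geometry $\C$ the following are equivalent:
\begin{itemize}
\item a triangle is a limit of projective images of $\C$;
\item $\C$ is not Gromov hyperbolic;
\item the bottom of the spectrum of $\C$ is zero.
\end{itemize}
\end{theo}

The last two conditions are no longer equivalent in dimension three
\cite{cv07}. Vernicos \cite{ver09} showed that in all dimensions the bottom of
the spectrum vanishes exactly when the geometry is amenable. As far as we know,
the convex sets for which this happens had not been identified beyond the plane.

Let us say that a point $x\in\C$ is \textsl{$\rho$-flat} if there is an open
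projective simplex $\Sx$ such that
$$
B_{\Sx}(x,\rho)\subset\C\subset\Sx,
$$
where $B_\Sx(x,\rho)$ is the closed ball of the Hilbert geometry of $\Sx$. We
denote by $\C_\rho$ the set of $\rho$-flat points. Everything in this paper
rests on the following inequality.

\begin{theo}\label{main}
For any $n\geq2$ and $\rho>0$ there is a constant $C(n,\rho)$ such that, in
every $n$-dimensional Hilbert geometry $\C$, every relatively compact open set
$U$ with Lipschitz boundary satisfies
$$
\vol(U\setminus\C_\rho)\leq C(n,\rho)\,\area(\partial U).
$$
\end{theo}

It determines the geometries which are amenable, and those whose entropy
vanishes.

\begin{theo}\label{amenable}
For an $n$-dimensional Hilbert geometry $\C$ the following are equivalent:
\begin{enumerate}[\rm(a)]
\item a simplex is a limit of projective images of $\C$;
\item $\inf_{x\in\C}\vol\bigl(B_\C(x,r)\bigr)\leq\omega_nr^n$ for all $r>0$,
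where $\omega_n$ is the volume of the euclidean unit ball;
\item $\C$ is amenable;
\item the bottom of the spectrum of $\C$ is zero.
\end{enumerate}
When they fail, there are $c,h>0$ such that
$\vol\bigl(B_\C(x,r)\bigr)\geq ce^{hr}$ for all $x\in\C$ and $r\geq1$.
\end{theo}

\begin{theo}\label{entropy}
Fix $o\in\C$ and let $\theta_\rho(r)$ be the proportion of the volume of
$B_\C(o,r)$ which lies outside $\C_\rho$. Then the volume entropy of $\C$ is
zero if and only if
$$
\liminf_{R\to+\infty}\frac1R\int_1^R\theta_\rho(r)\,dr=0
\quad\text{for every }\rho>0.
$$
\end{theo}

Applied to the sections of $\C$ by projective subspaces, Theorem \ref{main}
controls isoperimetry in every codimension. Define the \textsl{rank} $\rk(\C)$
as the largest $k$ such that, for every $\rho$, some $k$-dimensional section of
$\C$ has a $\rho$-flat point. Let $\FV_m(v)$ be the supremum of the filling
volumes of the integral $m$-cycles of volume at most $v$.

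\begin{theo}\label{filling}
Let $\C$ be an $n$-dimensional Hilbert geometry and let $1\leq m\leq n-1$.
Then, for $v\geq1$ and up to multiplicative constants,
\begin{itemize}
\item $\FV_m(v)\asymp v^{(m+1)/m}$ if $m<\rk(\C)$;
\item $\FV_m(v)\asymp v$ if $m\geq\rk(\C)$.
\end{itemize}
In the first case the constants depend only on $n$.
\end{theo}

No regularity of the boundary and no group action are assumed. By Benoist's
work \cite{benoist03}, rank one is equivalent to Gromov hyperbolicity, so
Theorem \ref{filling} extends his characterisation to all ranks. It is also the
counterpart, for Hilbert geometries, of the dichotomy that Gromov \cite{gromov}
conjectured for cocompact spaces of non-positive curvature. In that setting
Wenger proved the euclidean inequality \cite{wenger05}, and a sub-euclidean one
above the asymptotic rank \cite{wenger11}, by arguments valid for much more
general spaces. Leuzinger \cite{leuzinger} obtained the linear inequality for
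symmetric spaces; see also \cite{lsu} for asymptotic rank two.

As a corollary we obtain that the rank cannot decrease under a quasi-isometric
embedding. For a closed convex projective manifold, the largest dimension of a
properly embedded simplex in the universal cover is therefore a quasi-isometry
invariant of the fundamental group. We also show that such a manifold has small
entropy only if most of its points are $\rho$-flat.

The proof of Theorem \ref{main} uses the affine sphere of Cheng and Yau, which
Benoist and Hulin \cite{bh} and Tholozan \cite{tholozan} compared with the
Hilbert metric. The affine sphere has a natural harmonic map to a symmetric
space, see Labourie \cite{labourie} for surfaces. We pull back by this map a
regular Busemann function, the tool used in \cite{leuzinger}. To reach Theorem
\ref{filling} we approximate cycles in the nerve of a covering, as in
\cite{young,bwy}, and then cut up an almost minimal filling. These two steps
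are of a general nature and we claim no priority for them. What is specific to
Hilbert geometry is the estimate on simplices that makes them work.

\section{Notations}

Let $V=\R^{n+1}$. A \textsl{convex domain} $\C$ is the image in $\mathbb P(V)$
of a non-empty open convex cone $K$ whose closure contains no line. We denote by
$K^*$ the set of linear forms which are positive on $K$. The Hilbert distance is
\begin{equation}\label{distance}
d([x],[y])=\frac12\sup_{\ell,\ell'\in K^*}
\ln\frac{\ell(x)\,\ell'(y)}{\ell(y)\,\ell'(x)}
\leq\sup_{\ell\in K^*}\Bigl|\ln\frac{\ell(x)}{\ell(y)}\Bigr|.
\end{equation}
It is the length distance of a Finsler metric $F_\C$, which decreases when $\C$
increases. Segments are geodesics and the closed balls $B(x,r)=B_\C(x,r)$ are
compact and convex. A \textsl{section} of $\C$ is a non-empty intersection with
a projective subspace; its Hilbert metric is the restriction of that of $\C$.

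We write $\vol$ and $\area$ for the Busemann volume and area, that is, the
Hausdorff measures of dimensions $n$ and $n-1$, and $\|df\|$ for the dual norm
of the differential of a function. The \textsl{volume entropy} is
$$
\ent(\C)=\liminf_{r\to+\infty}\frac{\ln\vol\bigl(B(o,r)\bigr)}{r}.
$$
The geometry is \textsl{amenable} if $\inf_U\area(\partial U)/\vol(U)=0$, with
$U$ as in Theorem \ref{main}. The \textsl{bottom of the spectrum} is the
infimum of $\int\|df\|^2/\int f^2$ over the non-zero Lipschitz functions with
compact support. Unless we say otherwise, the letters $C$ and $c$ stand for
positive constants which depend only on $n$ and on the parameters written as
indices.

We shall often use Benz\'ecri's theorem \cite{benzecri}: the projective group
acts properly and cocompactly on the set of pointed convex domains $(\C,x)$ with
the Hausdorff topology. It implies, see \cite{cv07}, that in a suitable affine
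chart the metric of $B(x,R)$ is $C_R$-bi-lipschitz to the euclidean one, and
that
\begin{equation}\label{bounded}
c_R\leq\vol\bigl(B(x,R)\bigr)\leq C_R.
\end{equation}
Apply the euclidean Poincar\'e inequality to the convex set $B(z,R+1)$ and
integrate with respect to $z$. This gives, for any Lipschitz function $f$,
\begin{equation}\label{poincare}
\iint_{d(x,y)\leq R}|f(x)-f(y)|\,d\vol(x)\,d\vol(y)
\leq C_R\int_\C\|df\|\,d\vol.
\end{equation}

Flat points have the following two properties.

\begin{lema}\label{flat}
\begin{enumerate}[\rm(i)]
\item The pairs $(\C,x)$ for which $x$ is $\rho$-flat form an open set.
\item Given $r,\varepsilon>0$, there is $\rho\geq r$ such that if
$B_\Sx(x,\rho)\subset\C\subset\Sx$, then
$F_\Sx\leq F_\C\leq(1+\varepsilon)F_\Sx$ on $B_\Sx(x,r)$ and
$$
\vol\bigl(B_\C(x,r)\bigr)\leq(1+\varepsilon)^n\omega_nr^n.
$$
\end{enumerate}
\end{lema}

\begin{proof}
For (i), replace $\Sx$ by a slightly larger simplex containing its closure.
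Both inclusions then hold for all nearby pairs. For (ii), all pointed simplices
are projectively equivalent, so we may fix $(\Sx,x)$. As $\rho$ tends to
infinity the inclusions force $\C$ to converge to $\Sx$, whence the comparison
of the metrics. Finally $B_\C(x,r)\subset B_\Sx(x,r)$, and the latter has volume
$\omega_nr^n$ in the normed space $\Sx$.
\end{proof}

In particular a simplex is a limit of projective images of $\C$ if and only if
$\C_\rho\neq\emptyset$ for all $\rho$, that is, if and only if $\rk(\C)=n$.

We now recall the affine sphere. In the next statement, existence and
uniqueness are due to Cheng and Yau \cite{cy}; see \cite{fox} for the
formulation on the cone. The continuity is proved in \cite[Section 3]{bh}.

\begin{theo}\label{chengyau}
There is a unique smooth function $u\colon K\to\R$ with positive definite
Hessian which tends to $+\infty$ at $\partial K$ and satisfies
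$$
\det D^2u=e^{2u},\qquad u(tx)=u(x)-(n+1)\ln t\quad(t>0).
$$
It depends continuously on $K$, for the smooth convergence on compact sets.
\end{theo}

The Riemannian metric $g=D^2u$ is preserved by the linear isomorphisms between
cones. We identify $\C$ with the hypersurface $H=\{u=0\}$, and denote by
$\tilde x\in H$ the lift of $x\in\C$. Homogeneity gives $g_x(x,\cdot)=-du_x$ and
$g_x(x,x)=n+1$. Hence $(\tilde x,s)\mapsto e^s\tilde x$ is an isometry from
$\bigl(H\times\R,\,g|_H+(n+1)ds^2\bigr)$ onto $(K,g)$.

By Theorem \ref{chengyau} and Benz\'ecri's theorem, $g|_H$ is $C$-bi-lipschitz
to $F_\C$, and for $x\in K$, $v,w\in V$ and $\ell\in K^*$ one has
\begin{equation}\label{uniform}
|D^3u_x(v,v,w)|\leq C|v|_x^2|w|_x,\qquad
c\,\ell(x)\leq|\ell|_x\leq C\ell(x).
\end{equation}
Here $|\cdot|_x$ is the norm defined by $g_x$, or its dual. The second
inequality bounds the differential of $\ln\ell$, so there is a constant $C_0$
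such that
\begin{equation}\label{harnack}
\Bigl|\ln\frac{\ell(\tilde x)}{\ell(\tilde y)}\Bigr|\leq C_0\,d(x,y)
\qquad(x,y\in\C,\ \ell\in K^*).
\end{equation}

Finally, \textsl{chains} are integral currents with compact support in $\C$
\cite{federer}, and \textsl{cycles} are chains without boundary. Their volume
is the mass $\mass$ for the metric $g$; using the Hilbert metric instead would
only change the constants. We denote by $\|Z\|$ the mass measure of $Z$, and set
$\Fill(Z)=\inf\{\mass(Y)\mid\partial Y=Z\}$.

\section{Lower bound on the area of boundaries}

For a linear subspace $W\subset V$, define a function on $K$ by
$$
b_W(x)=\ln\det\bigl(g_x|_W\bigr).
$$
The determinant is computed in a fixed basis of $W$, and changing the basis only
adds a constant. Let $\Delta$ be the Laplace--Beltrami operator of $(K,g)$.

\begin{lema}\label{laplacian}
Let $x\in K$, and choose linear coordinates whose basis $e_1,\dots,e_{n+1}$ is
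$g_x$-orthonormal, with $e_1,\dots,e_k$ spanning $W$. Then
$$
\Delta b_W(x)=\sum_{a\leq k<j}\ \sum_{i=1}^{n+1}u_{aji}(x)^2,
$$
where the indices denote partial derivatives.
\end{lema}

\begin{proof}
In any linear coordinates $\ln\det(u_{ij})=2u+\text{constant}$. Differentiating
once and twice, and summing over repeated indices, we get
\begin{equation}\label{differentiated}
g^{ij}u_{ija}=2u_a,\qquad
g^{ij}u_{ijab}=g^{ip}g^{jq}u_{ija}u_{pqb}+2u_{ab}.
\end{equation}
The Christoffel symbols of $g$ are $\frac12g^{pq}u_{ijq}$, and
$g^{pq}u_q=-x^p$. By the first equality in (\ref{differentiated}), any smooth
function $f$ therefore satisfies
$$
\Delta f=g^{ij}f_{ij}+x^pf_p.
$$
The function $u_{ab}$ is homogeneous of degree $-2$, so the second equality in
(\ref{differentiated}) becomes
$$
\Delta(u_{ab})=g^{ip}g^{jq}u_{ija}u_{pqb}.
$$
At the point $x$ the matrix $(u_{ij})$ is the identity, and the chain rule gives
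$$
\Delta b_W=\sum_{a\leq k}\Delta(u_{aa})-\sum_{a,j\leq k}|\nabla u_{aj}|^2
=\sum_{a\leq k}\sum_{i,j}u_{aji}^2-\sum_{a,j\leq k}\sum_iu_{aji}^2.\qedhere
$$
\end{proof}

Given a complete flag $W_1\subset\dots\subset W_n\subset W_{n+1}=V$, we put
$$
b=b_{W_1}+\dots+b_{W_n}.
$$
This function is subharmonic. The difference $b(e^s\tilde x)-b(\tilde x)$ is a
constant multiple of $s$. Thus the restriction of $\Delta b$ to $H$ is the
Laplacian of the restriction of $b$, and we shall regard both as functions on
$\C$. As the space of flags is compact, Benz\'ecri's theorem gives
\begin{equation}\label{boundsb}
|\nabla b|\leq C,\qquad 0\leq\Delta b\leq C.
\end{equation}

\begin{lema}\label{rigidity}
If $b$ is harmonic for some flag, then $\C$ is a simplex.
\end{lema}

\begin{proof}
Each $b_W$ with $W$ in the flag is then harmonic on $K$. By Lemma
\ref{laplacian}, $D^3u_x(\xi,v,w)=0$ whenever $w\in W$ and $v$ is
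$g_x$-orthogonal to $W$. Let $\pi_x$ be the $g_x$-orthogonal projection onto $W$.
For fixed $v\in V$ and $w\in W$, differentiate the identity
$g_x(v-\pi_xv,w)=0$ in the direction $\xi$. We obtain
$g_x\bigl((\partial_\xi\pi)v,w\bigr)=0$. Since $(\partial_\xi\pi)v$ belongs to
$W$, it vanishes, and $\pi_x$ does not depend on $x$.

It follows that there is a basis of $V$ which is orthogonal for all the forms
$g_x$. In the corresponding coordinates $u_{ij}=0$ for $i\neq j$. As $K$ is
convex, $u_i$ depends on $x^i$ only, and $u(x)=\sum_if_i(x^i)$, where $f_i$ is
smooth on the projection $I_i$ of $K$ to the $i$-th axis. Hence $u$ extends
continuously to the connected open set $\prod_iI_i$. Since $u$ tends to infinity
at $\partial K$, this set does not meet $\partial K$, so it is equal to $K$.
Each $I_i$ is a cone different from $\R$, thus $K$ is an orthant.
\end{proof}

\begin{lema}\label{gap}
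For any $\rho>0$ there are $R,\delta>0$, depending only on $n$ and $\rho$, such
that for every convex domain $\C$, every flag and every $x\in\C\setminus\C_\rho$,
$$
\int_{B(x,R)}\Delta b\,d\vol\geq\delta.
$$
\end{lema}

\begin{proof}
Otherwise there are pointed domains $(\C_i,x_i)$, with $x_i$ not $\rho$-flat, and
flags for which the integral over $B(x_i,i)$ is less than $1/i$. After applying
projective maps and extracting a subsequence, the pointed domains converge to
some $(\C,x)$ and the flags converge too. By Theorem \ref{chengyau} the functions
$\Delta b_i$ converge to $\Delta b$ uniformly on compact sets, so $\Delta b=0$.
Then $\C$ is a simplex by Lemma \ref{rigidity}, and $x_i$ is $\rho$-flat for
large $i$ by Lemma \ref{flat}, which is a contradiction.
\end{proof}

We can now prove the functional form of Theorem \ref{main}.

\begin{prop}\label{functional}
Let $f\geq0$ be a Lipschitz function on $\C$ such that $f$ and $\|df\|$ are
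integrable. Then
$$
\int_{\C\setminus\C_\rho}f\,d\vol\leq C_\rho\int_\C\|df\|\,d\vol.
$$
\end{prop}

\begin{proof}
Multiplying by cut-off functions, we may assume that $f$ has compact support.
Choose any flag. We integrate by parts for the Riemannian volume, which is
comparable to $\vol$, and use (\ref{boundsb}) to get
\begin{equation}\label{parts}
\int_\C f\,\Delta b\,d\vol\leq C\int_\C\|df\|\,d\vol.
\end{equation}
With $R$ and $\delta$ given by Lemma \ref{gap}, and all integrals taken with
respect to $\vol$, we have
\begin{align*}
\delta\int_{\C\setminus\C_\rho}f
&\leq\iint_{d(x,y)\leq R}f(x)\,\Delta b(y)\\
&\leq\iint_{d(x,y)\leq R}f(y)\,\Delta b(y)
+C\iint_{d(x,y)\leq R}|f(x)-f(y)|.
\end{align*}
The first term is at most $C_R\int\|df\|$ by (\ref{bounded}) and (\ref{parts}),
and so is the second by (\ref{poincare}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply the proposition to $f=\bigl(1-d(\cdot,U)/t\bigr)_+$ and let $t$ tend to
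zero. As the boundary is Lipschitz, the upper limit of $\int\|df\|$ is at most
$C\area(\partial U)$.
\end{proof}

Let $v(r)=\vol\bigl(B(o,r)\bigr)$. For the ball of radius $r$ the same functions
give $\theta_\rho(r)v(r)\leq C_\rho v'(r)$ for almost every $r$. Since $v$ is
increasing, we can integrate to obtain
\begin{equation}\label{growth}
\int_1^R\theta_\rho(r)\,dr\leq C_\rho\ln\frac{v(R)}{v(1)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{amenable}]
If (a) fails, then $\C_\rho$ is empty for some $\rho$. By Theorem \ref{main},
(c) fails. Proposition \ref{functional} applied to $f^2$, followed by the
Cauchy--Schwarz inequality, gives $\int f^2\leq4C_\rho^2\int\|df\|^2$, so (d)
fails. Moreover $\theta_\rho=1$, and (\ref{growth}) together with
(\ref{bounded}) gives the exponential lower bound, uniformly in the centre.
Hence (b) fails as well.

If (a) holds, then (b) follows from Lemma \ref{flat}. Given $r$, choose $x$ with
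$\vol\bigl(B(x,r)\bigr)\leq2\omega_nr^n$ and let $f=\bigl(r-d(x,\cdot)\bigr)_+$.
By the lower bound of \cite{ver13}, $\vol\bigl(B(x,r/2)\bigr)\geq cr^n$.
Therefore $\int\|df\|^p\leq Cr^{-p}\int f^p$ for $p=1,2$. The case $p=2$ proves
(d). By the co-area inequality, the case $p=1$ provides a ball $U$ with
$\area(\partial U)\leq Cr^{-1}\vol(U)$, which proves (c).
\end{proof}

\begin{rmq}
The new part of Theorem \ref{amenable} is the necessity of (a). That a simplex
among the limits forces the bottom of the spectrum to vanish goes back to
\cite{cv06,ver09}.
\end{rmq}

\begin{proof}[Proof of Theorem \ref{entropy}]
Let $\Theta_\rho$ be the lower limit in the statement. By (\ref{growth}) we have
$\Theta_\rho\leq C_\rho\ent(\C)$, which is one implication.

For the converse fix $L\geq1$. By Lemma \ref{flat} we can choose $\rho$ such that
$\vol\bigl(B(x,L+2)\bigr)\leq2\omega_n(L+2)^n$ for all $x\in\C_\rho$. If
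$r\geq1$ and $y\in B(o,r+L)$, then $B(o,r)\cap B(y,L+2)$ contains a ball of
radius $1$ centred on the segment $[o,y]$. By Fubini's theorem and
(\ref{bounded}),
$$
v(r+L)\leq C\int_{B(o,r)}\vol\bigl(B(x,L+2)\bigr)\,d\vol(x)
\leq\bigl(AL^n+C_L\theta_\rho(r)\bigr)\,v(r),
$$
where $A\geq1$ depends only on $n$. Thus
$$
\ln v(r+L)-\ln v(r)\leq\ln(AL^n)+C_L\theta_\rho(r).
$$
The integral of the left-hand side over $[1,R]$ is at least
$L\ln v(R)-L\ln v(1+L)$. Dividing by $LR$ and taking lower limits, we get
$$
\ent(\C)\leq\frac{\ln(AL^n)+C_L\Theta_\rho}{L}.
$$
If all the $\Theta_\rho$ vanish, it remains to let $L$ tend to infinity.
\end{proof}

Closed convex projective manifolds can have arbitrarily small positive entropy
\cite{nie}. Proposition \ref{functional} describes what they look like.

\begin{cor}
Let $M=\C/\Gamma$ be a closed convex projective manifold of dimension $n$, and
let $M_\rho=\C_\rho/\Gamma$. Then
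$$
\vol(M\setminus M_\rho)\leq C_\rho\ent(\C)\,\vol(M).
$$
\end{cor}

\begin{proof}
For a cocompact action the lower limit defining the entropy is a limit. Hence,
for $s>\ent(\C)$, the integral $P(x)=\int_\C e^{-sd(x,y)}d\vol(y)$ converges. The
function $\ln P$ is $\Gamma$-invariant and $s$-Lipschitz. Put
$f_y(x)=e^{-sd(x,y)}/P(x)$. Then $\|df_y\|\leq2sf_y$, and so
$$
\int_{\C\setminus\C_\rho}f_y\,d\vol\leq2sC_\rho\int_\C f_y\,d\vol.
$$
Integrate with respect to $y$ over a fundamental domain. By invariance we may
instead let $x$ run over the fundamental domain and $y$ over $\C$. Since
$\int_\C f_y(x)\,d\vol(y)=1$, this gives
$\vol(M\setminus M_\rho)\leq2sC_\rho\vol(M)$.
\end{proof}

\section{Upper bound on filling volumes}

We begin with two tools which are available in every Hilbert geometry: coverings
of bounded multiplicity, and barycentres.

\begin{lema}\label{cover}
There is an integer $N$, depending only on $n$, with the following property. For
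every $s\geq1$, the domain $\C$ is covered by non-empty sets $U_\alpha$ of
diameter at most $Cs$, which can be coloured with $N$ colours so that two sets
of the same colour are at distance at least $10s$.
\end{lema}

\begin{proof}
Let $X$ be the space of positive definite quadratic forms of determinant one on
$V$, with the distance $d_X(q,q')=\sup_{v\neq0}|\ln q(v)-\ln q'(v)|$. This
distance is bi-lipschitz to the Riemannian one, for which $X$ is a homogeneous
Hadamard manifold. Lang and Schlichenmaier \cite[Sections 2 and 3]{ls} proved
that such a manifold has finite Nagata dimension. That is, for every $t>0$ it is
covered by sets of diameter at most $Ct$, with $N$ colours, two sets of the same
colour being at distance at least $t$.

Consider the map $x\mapsto g_{\tilde x}$ from $\C$ to $X$. It is $C$-Lipschitz by
the first inequality in (\ref{uniform}). By the second one and (\ref{distance}),
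$$
d(x,y)\leq\sup_{\ell\in K^*}
\Bigl|\ln\frac{|\ell|_{\tilde x}}{|\ell|_{\tilde y}}\Bigr|+C
\leq\frac12d_X(g_{\tilde x},g_{\tilde y})+C.
$$
It suffices to pull back a covering of $X$, with $t$ a large multiple of $s$.
\end{proof}

Given $T>0$, points $x_0,\dots,x_j$ of $\C$ and weights $\lambda_i\geq0$ of sum
one, we set
$$
\beta_T(x;\lambda)=\Bigl[\,\sum_{i=0}^j\bigl(e^{T\lambda_i}-1\bigr)\tilde x_i\Bigr]\in\C.
$$
Points of weight zero play no role. We denote by $[x_0,\dots,x_j]$ the
\textsl{straight simplex} with these vertices. As a chain it is their oriented
convex hull, or zero if they are projectively dependent. In an affine chart,
$\beta_T(x;\cdot)$ is the affine parametrisation of the convex hull, composed
with a smooth self-map of the standard simplex which preserves each face. Hence
it sends the standard simplex to the chain $[x_0,\dots,x_j]$, whatever $T$ is.

\begin{lema}\label{barycentre}
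Suppose that $\{x_0,\dots,x_j\}$ has diameter at most $r$ and that
$T\geq(j+1)(C_0r+1)$. Then, for all points $x'_i$ and weights $\lambda,\lambda'$,
$$
d\bigl(\beta_T(x;\lambda),\beta_T(x';\lambda')\bigr)
\leq2T\sum_i|\lambda_i-\lambda'_i|+C_0\max_id(x_i,x'_i).
$$
In particular $\mass\bigl([x_0,\dots,x_j]\bigr)\leq Cr^j$ when $r\geq1$.
\end{lema}

\begin{proof}
For $\ell\in K^*$ let $\Phi=\sum_i(e^{T\lambda_i}-1)\ell(\tilde x_i)$. By
(\ref{distance}) it is enough to bound the variation of $\ln\Phi$. Some weight
$\lambda_k$ is at least $1/(j+1)$, so (\ref{harnack}) gives
$\Phi\geq e^{C_0r}\ell(\tilde x_k)\geq\ell(\tilde x_i)$ for every $i$. Therefore
$$
0\leq\frac{\partial\Phi}{\partial\lambda_i}
=T(e^{T\lambda_i}-1)\ell(\tilde x_i)+T\ell(\tilde x_i)\leq2T\Phi.
$$
This bounds the effect of changing the weights. The effect of then changing the
points is bounded directly by (\ref{harnack}).
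\end{proof}

Above the rank, Theorem \ref{main} saves one power of $r$ in the last estimate.

\begin{lema}\label{thin}
Let $\rk(\C)\leq m\leq n-1$. There is a constant $A$, depending on $\C$, such that
every straight $(m+1)$-simplex whose vertex set has diameter at most $r$, with
$r\geq1$, has mass at most $Ar^m$.
\end{lema}

\begin{proof}
There is $\rho$ such that no section of dimension $m+1$ has a $\rho$-flat point.
A non-degenerate simplex spans such a section, in which we apply Theorem
\ref{main}. Its volume is at most $C_\rho$ times the area of its boundary, and
this area is at most $Cr^m$ by Lemma \ref{barycentre}.
\end{proof}

Next we replace an arbitrary cycle by one made of straight simplices. We use the
deformation theorem of Federer and Fleming in the following form, see
\cite[Theorem 10.3.3]{epstein} and \cite[Appendix]{bwy}. Let $\Sigma$ be a finite
complex of regular euclidean simplices of a fixed size. Then every integral
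$m$-cycle $E$ in $\Sigma$ can be written $E=P+\partial Q$, where $P$ is a
simplicial cycle, $Q$ is an integral chain in $\Sigma$, and
$\mass(P)+\mass(Q)\leq C\mass(E)$. The constant depends only on the dimension of
$\Sigma$.

\begin{lema}\label{approximation}
Let $Z$ be an $m$-cycle in $\C$, with $m\geq1$, and let $s\geq1$. Then
$Z=Z'+\partial Y$, where $\mass(Y)\leq Cs\,\mass(Z)$ and $Z'$ is the straight
realisation of a simplicial cycle. This cycle has at most $Cs^{-m}\mass(Z)$
simplices, counted with multiplicity, and its vertices are within distance $Cs$
of the support of $Z$.
\end{lema}

\begin{proof}
Take the covering of Lemma \ref{cover}, choose $p_\alpha\in U_\alpha$ and put
$$
\chi_\alpha=\bigl(1-d(\cdot,U_\alpha)/s\bigr)_+,\qquad
\lambda_\alpha=\chi_\alpha\Big/\sum_{\alpha'}\chi_{\alpha'}.
$$
The denominator is at least $1$. On a ball $B(x,s)$ at most one function
$\chi_\alpha$ of each colour is not identically zero, and the corresponding
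points $p_\alpha$ are within $Cs$ of $x$. Hence $\lambda=(\lambda_\alpha)$ is a
$C/s$-Lipschitz map from $\C$ to a simplicial complex of dimension less than $N$.
Let $\Sigma$ be the smallest subcomplex containing the image of the support of
$Z$; it is finite.

Let $T$ be a sufficiently large multiple of $s$. By Lemma \ref{barycentre} the map
$\psi(\mu)=\beta_T\bigl((p_\alpha);\mu\bigr)$ is $Cs$-Lipschitz on each simplex
of $\Sigma$. By the same lemma, the homotopy
$$
h(t,x)=\beta_T\bigl(x,(p_\alpha);\,1-t,\,(t\lambda_\alpha(x))\bigr),
\qquad t\in[0,1],
$$
from the identity to $\psi\circ\lambda$ is $C$-Lipschitz in $x$ and
$Cs$-Lipschitz in $t$.

We have $\mass(\lambda_\#Z)\leq Cs^{-m}\mass(Z)$. Write $\lambda_\#Z=P+\partial Q$
by the deformation theorem. Then $Z'=\psi_\#P$ and
$Y=\psi_\#Q-h_\#([0,1]\times Z)$ have the required properties.
\end{proof}

\begin{prop}\label{upper}
Let $Z$ be an $m$-cycle in $\C$, with $1\leq m\leq n-1$. Then
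$$
\Fill(Z)\leq C\max\bigl\{\mass(Z),\mass(Z)^{(m+1)/m}\bigr\}.
$$
If $m\geq\rk(\C)$, then $\Fill(Z)\leq A\,\mass(Z)$, where $A$ depends only on $\C$.
\end{prop}

\begin{proof}
In Lemma \ref{approximation}, take $s=\max\{1,C\mass(Z)^{1/m}\}$ with $C$ large.
The number of simplices is then less than one, so $Z'=0$. This is the first
inequality.

Suppose now that $m\geq\rk(\C)$. In the rest of the proof $A$ denotes constants
which depend only on $\C$, and $\gamma=m/(m+1)$. We first claim that, for
$r\geq1$,
\begin{equation}\label{local}
\Fill(E)\leq Ar^\gamma\,\mass(E)
\end{equation}
for every $m$-cycle $E$ whose support has diameter at most $r$. Indeed, apply
Lemma \ref{approximation} to $E$ with $s=r^\gamma\leq r$, and join each simplex
of the resulting cycle $E'$ to a fixed point of the support of $E$. We obtain a
filling of $E'$ by at most $Cs^{-m}\mass(E)$ straight simplices of diameter at
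most $Cr$. By Lemma \ref{thin},
$$
\Fill(E)\leq A\bigl(s+r^ms^{-m}\bigr)\mass(E)=2Ar^\gamma\,\mass(E),
$$
which proves the claim.

Now let $\eta>0$, and let $Y$ be a filling of $Z$ with
$\mass(Y)\leq\Fill(Z)+\eta$. Take the covering of Lemma \ref{cover} at a scale
$r\geq1$ to be chosen, and let $O_\alpha$ be the open $r$-neighbourhood of
$U_\alpha$. Only finitely many of these sets meet the support of $Y$, and those
of the same colour are disjoint. By the slicing theorem \cite[4.2.1]{federer}
there is $t_\alpha\in(0,r)$ such that the restriction $Y_\alpha$ of $Y$ to
$\{d(\cdot,U_\alpha)<t_\alpha\}$ is a chain and
$$
\mass(\partial Y_\alpha)\leq\|Z\|(O_\alpha)+\frac Cr\|Y\|(O_\alpha).
$$
Fix a colour. If we replace every $Y_\alpha$ of that colour by another filling
of $\partial Y_\alpha$, we get another filling of $Z$. Hence, the sums being taken
over that colour,
$$
\Fill(Z)\leq\mass(Y)-\sum\mass(Y_\alpha)+\sum\Fill(\partial Y_\alpha).
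$$
The support of $\partial Y_\alpha$ has diameter at most $Cr$, so (\ref{local})
yields
$$
\sum\mass(Y_\alpha)\leq\eta+Ar^\gamma\bigl(\mass(Z)+r^{-1}\mass(Y)\bigr).
$$
Since the sets $U_\alpha$ cover $\C$, adding these inequalities over the $N$
colours gives
$$
\mass(Y)\leq N\eta+NAr^\gamma\,\mass(Z)+NAr^{\gamma-1}\mass(Y).
$$
As $\gamma<1$, we can choose $r$, independently of $Z$ and $\eta$, so that
$NAr^{\gamma-1}\leq1/2$. Letting $\eta$ tend to zero, we conclude that
$\Fill(Z)\leq2NAr^\gamma\,\mass(Z)$.
\end{proof}

Below the rank, the euclidean inequality cannot be improved.

\begin{lema}\label{cubes}
Let $1\leq m<\rk(\C)$ and $a>0$. There are an $m$-cycle $Z_a$ and a
$C$-Lipschitz map $\pi\colon\C\to\R^{m+1}$ such that $\mass(Z_a)\leq Ca^m$ and
$\pi_\#Z_a$ is the boundary of the cube $[0,a]^{m+1}$.
\end{lema}

\begin{proof}
Let $k=\rk(\C)$, and let $\rho$ be large, depending on $a$. There are a
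$k$-dimensional section $\mathcal D$ of $\C$, a point $x$ and a simplex $\Sx$
with $B_\Sx(x,\rho)\subset\mathcal D\subset\Sx$. Let $\ell_0,\dots,\ell_k$ be the
linear forms which define the facets of $\Sx$, normalised by
$\ell_i(\tilde x)=1$. By the Hahn--Banach theorem they extend to elements of
$K^*$. The map
$$
\Lambda=\bigl(\ln(\ell_i/\ell_0)\bigr)_{1\leq i\leq k}
$$
is $C$-Lipschitz on $\C$ by (\ref{distance}). It is also a $C$-bi-lipschitz
bijection from the Hilbert geometry of $\Sx$ onto $\R^k$. Let $Q\subset\Sx$ be the
preimage of $[0,a]^{m+1}\times\{0\}$ under this bijection. By Lemma \ref{flat},
if $\rho$ is large then $Q\subset\mathcal D$ and $F_{\mathcal D}\leq2F_\Sx$ on
$Q$. Take $Z_a=\partial Q$, and let $\pi$ consist of the first $m+1$ coordinates
of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filling}]
The upper bounds are Proposition \ref{upper}. If $m<\rk(\C)$, the map $\pi$ sends
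any filling of $Z_a$ to the cube, so $\Fill(Z_a)\geq ca^{m+1}$. Hence
$\FV_m(v)\geq cv^{(m+1)/m}$. For the linear lower bound, take a non-zero cycle $Z$
of mass at most one, and a smooth form $\phi$ with compact support such that
$Z(\phi)=1$. By Stokes' formula, the filling volume of $pZ$ is at least
proportional to $p$ for all integers $p\geq1$.
\end{proof}

We end with the invariance of the rank.

\begin{cor}\label{qi}
If a Hilbert geometry $\C$ embeds quasi-isometrically in a Hilbert geometry $\C'$,
of any dimension, then $\rk(\C)\leq\rk(\C')$.
\end{cor}

\begin{proof}
Let $f$ be the embedding; here the constants may depend on $f$ and $\C'$. Take
$p_\alpha$ and $\lambda$ as in the proof of Lemma \ref{approximation}, with $s=1$.
For $T$ large, the map $x\mapsto\beta_T\bigl((f(p_\alpha));\lambda(x)\bigr)$ is
Lipschitz by Lemma \ref{barycentre}. It is at bounded distance from $f$, because
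balls are convex. We may thus assume that $f$ is Lipschitz.

Suppose that $m=\rk(\C')<\rk(\C)$, and take $Z_a$ and $\pi=(\pi_i)$ from Lemma
\ref{cubes}. There are $L$ and $A$, independent of $a$, such that
$$
|\pi_i(x)-\pi_i(x')|\leq L\,d_{\C'}\bigl(f(x),f(x')\bigr)+A.
$$
The functions $\pi'_i(y)=\inf_x\{\pi_i(x)+L\,d_{\C'}(f(x),y)\}$ are therefore
finite and $L$-Lipschitz on $\C'$, and $|\pi'_i\circ f-\pi_i|\leq A$. For $a>2A$,
the linear homotopy between $\pi'_\#f_\#Z_a$ and the boundary of $[0,a]^{m+1}$
avoids the open cube $(A,a-A)^{m+1}$. Hence $\pi'$ sends any filling of $f_\#Z_a$
to a chain which has multiplicity one on that cube, and
$$
\Fill(f_\#Z_a)\geq c(a-2A)^{m+1},\qquad\mass(f_\#Z_a)\leq Ca^m.
$$
In particular the cycle $f_\#Z_a$ is not zero, so $m<\dim\C'$. For large $a$ this
contradicts Proposition \ref{upper}.
\end{proof}

\begin{cor}
Let $M=\C/\Gamma$ be a closed convex projective manifold. The following numbers
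are equal to $\rk(\C)$:
\begin{itemize}
\item the largest dimension of a properly embedded simplex, that is, of a section
of $\C$ which is a simplex;
\item the largest $k$ such that $\R^k$ embeds quasi-isometrically in $\Gamma$.
\end{itemize}
\end{cor}

\begin{proof}
The group $\Gamma$ is quasi-isometric to $\C$. A $k$-simplex has rank $k$ and is
bi-lipschitz to $\R^k$. So the first number is at most the second, which is at
most $\rk(\C)$ by Corollary \ref{qi}.

Conversely, take sections $\mathcal D_i$ of dimension $\rk(\C)$ with an $i$-flat
point $x_i$. After moving them by elements of $\Gamma$ and extracting a
subsequence, $(\mathcal D_i,x_i)$ converges to a pointed section $(\mathcal D,x)$
of $\C$. Some projective images of $(\mathcal D_i,x_i)$ converge to a pointed
simplex. As the action in Benz\'ecri's theorem is proper, $\mathcal D$ is a
simplex.
\end{proof}

\end{document}
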